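\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\WW}{{\mathcal W}}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\diam}{diam}
\newcommand{\cf}{{\it cf.}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\title[Amenable monsters of almost maximal growth]{Amenable monsters of almost maximal growth among the quotients of cubulated hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinite finitely generated simple amenable groups all of whose proper subgroups are locally finite.
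Every non-elementary cubulated hyperbolic group~$G$ has such a quotient, with exponential growth rate arbitrarily close to that of~$G$ for any given geometric distance.
These quotients are divisible.
Their conjugacy growth is not exponential, which disproves a conjecture of Guba and Sapir.
\end{abstract}

\maketitle

\section{Introduction}

This article deals with the following question: how much of the structure of a hyperbolic group must survive in a quotient which grows almost as fast?

Let $G$ be a group acting \emph{geometrically}, that is, properly and cocompactly by isometries, on a proper geodesic Gromov hyperbolic space~$X$ with origin~$O$.
Set $\|g\|=|O\,g(O)|$ and let $B_G(R)$ be the set of elements of norm at most~$R$.
The ball~$B_{\bar G}(R)$ of a quotient~$\bar G$ of~$G$ is the image of~$B_G(R)$, and the \emph{exponential growth rate} of~$\bar G$ is
\[
\omega(\bar G)=\limsup_{R\to\infty}\frac{\log\card B_{\bar G}(R)}{R}.
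\]
R.~Grigorchuk and P.~de~la~Harpe~\cite{grh} asked whether this number drops as soon as the kernel is infinite, a property known as growth tightness.
This was proved by G.~Arzhantseva and I.~Lysenok~\cite{al} for word metrics, by A.~Sambusetti~\cite{sam} for negatively curved manifolds, and by S.~Sabourau in general.

\begin{theorem}[\cite{sab}] \label{theo:sab}
If $G$ is non-elementary, then $\omega(G/N)<\omega(G)$ for every infinite normal subgroup~$N$.
\end{theorem}

L.~Ding and W.~Yang~\cite{dy1} recently established growth tightness for all word metrics on acylindrically hyperbolic groups.
The drop can be arbitrarily small~\cite{cou,yang,dy2}.
For a free group with its standard metric, this already happens for amenable quotients: G.~Arzhantseva, V.~Guba and L.~Guyot~\cite{agg} found virtually solvable examples. \\

Hyperbolic groups also have much more exotic quotients, often called monsters, which are produced by iterated small cancellation.
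Among them are the infinite groups of A.~Olshanskii whose proper subgroups are finite~\cite{ol91,ol93}.
Related methods gave the finitely generated divisible groups of V.~Guba~\cite{guba} and the groups with two conjugacy classes of D.~Osin~\cite{os10}.
These constructions are usually associated with non-amenability.
They provided the first non-amenable groups without non-abelian free subgroups, and a generic limit of hyperbolic groups has Kazhdan's property~(T), \cf~\cite{cha}.
We show that a large part of this theory can be carried out so that the limit is amenable, while almost no growth is lost.

\begin{definition}
A group is \emph{cubulated} if it acts geometrically on a ${\rm CAT}(0)$ cube complex.
It is \emph{locally finite} if its finitely generated subgroups are finite, and \emph{divisible} if each of its elements is an $m$-th power for every~$m\geq1$.
\end{definition}

Cubulated hyperbolic groups include free groups, hyperbolic surface groups, finitely presented $C'(1/6)$ groups~\cite{wi04} and the fundamental groups of closed hyperbolic $3$-manifolds~\cite{km,bw}.
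In our main result, the space~$X$ need not be related to a cube complex.

\begin{theorem} \label{theo:main}
Let $G$ be a non-elementary cubulated group acting geometrically on a proper geodesic Gromov hyperbolic space~$X$.
For every $\eta>0$, the group~$G$ has an infinite quotient~$\bar G$ such that
\begin{enumerate}
\item $\bar G$ is amenable and $\omega(\bar G)>\omega(G)-\eta$; \label{m1}
\item $\bar G$ is simple and every proper subgroup of~$\bar G$ is locally finite; \label{m2}
\item every finite group embeds in~$\bar G$, and every isomorphism between finite subgroups of~$\bar G$ is induced by a conjugation; \label{m3}
\item there are arbitrarily large~$R$ such that $B_{\bar G}(R)$ meets at most $R^2$ conjugacy classes. \label{m4}
\end{enumerate}
\end{theorem}

To our knowledge, the following consequences are new already when $G$ is free of rank two.
\begin{itemize}
\item There is an infinite finitely generated amenable group in which every finite subset generates either a finite subgroup or the whole group.
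The first infinite finitely generated simple amenable groups, due to K.~Juschenko and N.~Monod~\cite{jm}, and the torsion examples of V.~Nekrashevych~\cite{nek} come from dynamics on the Cantor set and have many infinite finitely generated proper subgroups.
\item There is a nontrivial finitely generated amenable divisible group.
Indeed, $\bar G$ is a torsion group by~\eqref{m2}. By~\eqref{m3}, an element of order~$q$ is conjugate to the $m$-th power of an element of order~$qm$.
\item There is an amenable group of exponential growth whose conjugacy growth function has no exponential lower bound.
V.~Guba and M.~Sapir~\cite{gs} conjectured that no such group exists. Their conjecture holds for solvable groups~\cite{bc}.
\end{itemize}

The theorem also has a Riemannian form.
The volume growth rate of a normal cover of a closed manifold is that of its deck group, and the bottom~$\lambda_0$ of its Laplace spectrum vanishes when this group is amenable~\cite{bro}.

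\begin{corollary}
Let $M$ be a closed surface of genus at least two or a closed hyperbolic $3$-manifold, endowed with an arbitrary Riemannian metric.
For every $\eta>0$, there is a normal cover~$\bar M$ with infinite simple deck group such that $\lambda_0(\bar M)=0$ and $\omega(\bar M)>\omega(\tilde M)-\eta$.
\end{corollary}

By Theorem~\ref{theo:sab}, the value~$\omega(G)$ cannot be attained in Theorem~\ref{theo:main}.
Some assumption besides hyperbolicity is needed, since the amenable quotients of a Kazhdan group are finite.
Our groups contain infinite locally finite subgroups, and we leave open whether an infinite finitely generated amenable group can have all its proper subgroups finite.
Note also that \eqref{m4} only concerns a sequence of radii. \\

The proof follows the inductive scheme of~\cite{ol93}, but keeps all the intermediate groups cubulated.
It relies on the theorems of I.~Agol~\cite{agol} and D.~Wise~\cite{wi21}, and is outlined in the next section.

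\begin{notation}
We write $|xy|$ for a distance, $[x,y]$ for a geodesic segment and $(x|y)_z$ for a Gromov product.
Cube complexes carry the graph metric of their $1$-skeleton.
\end{notation}

\section{Outline of the proof}

Fix a group as in Theorem~\ref{theo:main}, with a finite symmetric generating set~$S$.
Let $\CC$ be the family of its quotients which are non-elementary, hyperbolic, cubulated and without nontrivial finite normal subgroup.
Each of them carries the image of~$S$ and the quotient norm, which is quasi-isometric to a word norm.
Until the last section, $G$ denotes an arbitrary group of~$\CC$.

\begin{definition}
Let $F\subset G\setminus\{e\}$ be finite and $\eta>0$.
A quotient~$\bar G$ of~$G$ is \emph{$(F,\eta)$-mild} if $\bar G\in\CC$, no element of~$F$ has trivial image and $\omega(\bar G)>\omega(G)-\eta$.
A property \emph{can be achieved by mild quotients} if, for all $F$ and~$\eta$, it holds in some $(F,\eta)$-mild quotient.

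A subgroup of~$G$ is \emph{small} if it has a finite index subgroup which lies in a quasiconvex subgroup of infinite index in~$G$.
\end{definition}

We will always assume $\eta<\omega(G)$, so that the growth estimate forces $\bar G$ to be non-elementary.
A property obtained after a bounded number of arbitrarily mild steps can itself be achieved by mild quotients.

The construction rests on two complementary statements.

\begin{proposition} \label{prop:small}
Let $H$ be a small subgroup of~$G$.
The finiteness of the image of~$H$ can be achieved by mild quotients.
\end{proposition}

\begin{proposition} \label{prop:large}
Let $H$ be a subgroup of~$G$ which is not small, and let $s\in G$.
That the image of~$H$ contains the image of~$s$ can be achieved by mild quotients.
\end{proposition}

Applying them to every finitely generated subgroup in turn leads to a limit whose proper subgroups are locally finite.

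Amenability also comes from Proposition~\ref{prop:small}.
By cutting a large finite cover of a cube complex along a hyperplane of bounded size, we find a small subgroup~$H$ such that $H\backslash G$ contains an almost invariant finite set.
Once $H$ has been made finite, this set yields an almost invariant probability measure on the group, and thus on all its quotients.

This step must be repeated infinitely often, which is why the cube complex has to be retained.
The main work is to prove Proposition~\ref{prop:large} with a relator whose quotient is still cubulated, in the presence of torsion.
This is done in Sections~\ref{sec:rel} to~\ref{sec:abs}.

\section{Classical results about hyperbolic groups and cube complexes}

We refer to~\cite{gh,bh} for the basic theory.
A hyperbolic group has finitely many conjugacy classes of finite subgroups, and their normalizers are quasiconvex.
It has a maximal finite normal subgroup.
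An element~$g$ of infinite order lies in a unique maximal virtually cyclic subgroup~$E(g)$, and its stable norm is bounded below independently of~$g$.
Two such elements are \emph{commensurable} if they have conjugate nontrivial powers.

\begin{lemma} \label{lem:hyp}
In a $\delta$-hyperbolic geodesic space, let $p$ and~$q$ be nearest point projections of $x$ and~$y$ to a geodesic~$A$.
The following hold, with implicit constants depending only on~$\delta$.
\begin{enumerate}
\item If $y\in A$, then $[x,y]$ passes within~$O(1)$ of~$p$. \label{h1}
\item If $|pq|$ is large enough, then $[x,y]$ passes within~$O(1)$ of~$p$ and~$q$, and $|xy|=|xp|+|pq|+|qy|+O(1)$. \label{h2}
\item Let $z_0,\dots,z_k$ be points with $(z_{i-1}|z_{i+1})_{z_i}\leq C$, whose consecutive distances are large enough in terms of $C$ and~$\delta$.
Then the piecewise geodesic through them is a uniform quasi-geodesic, and $[z_0,z_k]$ passes within $C+O(1)$ of the~$z_i$ in order. \label{h3}
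\end{enumerate}
\end{lemma}

We denote by~$\diam_A(B)$ the diameter of the projection of a set~$B$ to~$A$.
If $B$ is a geodesic or a convex set, this is, up to~$O(1)$, the length along which $B$ \emph{follows}~$A$, that is, stays within~$O(1)$ of it. \\

The \emph{carrier}~$\hat U$ of a hyperplane~$U$ in a ${\rm CAT}(0)$ cube complex is the union of the cubes meeting~$U$.
Carriers and half-spaces are convex, and a geodesic crosses each hyperplane at most once.

\begin{theorem} \label{theo:cube}
Let $K$ be a hyperbolic group.
\begin{enumerate}
\item $K$ is cubulated if and only if it is virtually compact special~\cite{agol,wi21}.
In this case, $K$ is residually finite, virtually torsion-free, and its quasiconvex subgroups are separable~\cite{hw}.
\item If $K$ is cubulated, the cube complex can be chosen \emph{essential}: each half-space contains points arbitrarily far from its hyperplane~\cite{cs}.
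\item After subdividing the cube complex twice, every finite subgroup fixes a vertex, and every element of infinite order translates some geodesic line, called its \emph{axis}, by an even length~\cite{hag}.
\end{enumerate}
\end{theorem}

In particular, the quotient of a cubulated hyperbolic group by a finite normal subgroup is cubulated.
In an essential complex, hyperplane stabilizers are quasiconvex of infinite index.

\begin{theorem}[Bergeron--Wise~\cite{bw}] \label{theo:bw}
Let $K$ be a hyperbolic group.
Suppose that for any two distinct points of~$\partial K$, there is a quasiconvex codimension one subgroup~$J$ such that these points lie in components of $\partial K\setminus\partial J$ belonging to different $J$-orbits.
Then $K$ is cubulated.
\end{theorem}

Let $\PP$ be a finite almost malnormal family of infinite quasiconvex subgroups of a hyperbolic group~$K$.
The \emph{cusped space}~$Z$ of~$(K,\PP)$, \cf~\cite{gm08}, is a locally finite hyperbolic graph which contains the Cayley graph, with base vertex~$o=e$.
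The group~$K$ acts freely on its vertices, and the elements conjugate into a member of~$\PP$ are not loxodromic.
A non-elementary subgroup which is not conjugate into a member of~$\PP$ contains two loxodromic elements without common fixed point.

A \emph{filling} is the quotient~$\bar K$ of~$K$ by the normal closure of subgroups $N_P\lhd P$, for $P\in\PP$.
In this article, the~$N_P$ always have finite index.
A statement holds for \emph{long} fillings if it holds whenever the~$N_P$ avoid some finite set of nontrivial elements.

\begin{theorem} \label{theo:fill}
With these notations, the following hold.
\begin{enumerate}
\item For long fillings, $\bar K$ is hyperbolic and each $P/N_P$ embeds in it~\cite{os07,gm08}. \label{f1}
\item There is~$\delta$ such that $Z$ and the cusped spaces~$\bar Z$ of all long fillings are $\delta$-hyperbolic.
Given~$R$, for long fillings the natural map $Z\to\bar Z$ sends the $R$-ball about~$o$ isometrically onto the $R$-ball about its image~$\bar o$, \cf~\cite{agm09,gm18}. \label{f2}
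\item If $K$ is cubulated, there are finite index subgroups $P'\leq P$ such that $\bar K$ is cubulated whenever $N_P\leq P'$ for all~$P$.
This is Wise's malnormal special quotient theorem~\cite{wi21,agm16}. \label{f3}
\end{enumerate}
\end{theorem}

The \emph{height} of a subgroup~$H$ is the largest number of distinct cosets~$g_iH$ such that $\bigcap g_iHg_i^{-1}$ is infinite.
It is finite for quasiconvex subgroups~\cite{gmrs}, and vanishes exactly when $H$ is finite.

\begin{theorem}[Agol--Groves--Manning, {\cite[\S4]{agm09} and \cite[Appendix]{agol}}] \label{theo:height}
Let $H$ be an infinite quasiconvex subgroup of a hyperbolic group~$K$, and let $F\subset K\setminus H$ be finite.
There are a family~$\PP$ as above and finite index subgroups $P'\leq P$, each conjugate into~$H$, with the following property.
For long fillings with $N_P\leq P'$, the image of~$H$ is quasiconvex, has smaller height than~$H$, and is disjoint from the image of~$F$.
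\end{theorem}

Finally, we need small cancellation theory over hyperbolic groups, with Greendlinger's lemma, in the following asymptotic form.

\begin{theorem}[{\cite[\S6]{ol93}, \cite{del}}] \label{theo:sc}
Let $K$ act geometrically on a hyperbolic graph.
Let $r_n\in K$ translate a geodesic line~$L_n$ by $\ell_n\to\infty$.
Suppose that $\diam_{L_n}(gL_n)=o(\ell_n)$, uniformly for $g\notin\langle r_n\rangle$.
Then for large~$n$, the quotient of~$K$ by the normal closure~$N$ of~$r_n$ is hyperbolic.
Furthermore, for every vertex~$x$ and every $g\in N\setminus\{e\}$, some translate~$A$ of~$L_n$ satisfies $\diam_A(\{x,gx\})\geq\ell_n-o(\ell_n)$, with an error independent of $x$ and~$g$.
\end{theorem}

\section{Free semigroups of large growth}

In this section, we show that a lower bound on the growth rate can be read from finitely many distances.
Arguments of this kind appear in~\cite{yang,fs}.

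\begin{lemma} \label{lem:T}
Let $G\in\CC$ act properly on a locally finite $\delta$-hyperbolic graph~$Z$ with base vertex~$o$, with two loxodromic elements without common fixed point.
For every $\eta>0$, there is a finite set $T\subset G$ with
\begin{equation} \label{eq:T}
\log\card T>(\omega(G)-\eta)\max_{t\in T}\|t\|
\end{equation}
and with the following property.
Let $G$ act on a $\delta$-hyperbolic graph with base vertex~$o'$, so that $|go'\,g'o'|=|go\,g'o|$ for $g,g'\in T\cup T^{-1}\cup\{e\}$.
Then distinct positive words in~$T$ send~$o'$ to distinct points, and the prefixes of each word send~$o'$ to a uniform quasi-geodesic.
\end{lemma}

\begin{proof}
Choose neighborhoods $V^+$ and~$V^-$ in $Z\cup\partial Z$ of two limit points of~$G$, with disjoint closures.
The products $(x|y)_o$ with $x\in V^-$ and $y\in V^+$ are bounded by some~$C$.
Take high powers of loxodromic elements with attracting points in~$V^\pm$ and distinct repelling points.
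This gives elements $f_1^\pm,f_2^\pm,f_3^\pm$ and, for each sign, pairwise disjoint sets $V_1^\pm,V_2^\pm,V_3^\pm$ such that $f_i^\pm$ maps the complement of~$V_i^\pm$ into~$V^\pm$.

Let $g\in B_G(R)$ and $t=f_i^+g(f_j^-)^{-1}$.
For each~$j$, the condition $to\in V^+$ fails for at most one~$i$.
For each~$i$, the condition $t^{-1}o\in V^-$ fails for at most one~$j$.
Thus both hold for one of the nine pairs~$(i,j)$.
We obtain at least $\frac19\card B_G(R)$ such elements~$t$, of norm at most $R+O(1)$.

The integer $|o\,to|$ takes $O(R)$ values on them, and the action is proper.
Given a constant~$D$, we can therefore extract a set~$T$, with $\card B_G(R)\leq O(R)\card T$, such that the points~$to$ lie on one sphere about~$o$ and are $D$-separated.
For suitable large~$R$, the inequality~\eqref{eq:T} holds and the radius of this sphere exceeds~$D$.

Choose $D$ large in terms of $C$ and~$\delta$.
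As $(t^{-1}o'|t'o')_{o'}\leq C$ for $t,t'\in T$, Lemma~\ref{lem:hyp}.\eqref{h3} applies to the prefixes of any word.
In particular, no nonempty word fixes~$o'$.
Suppose two words beginning with $t$ and~$t'$ send~$o'$ to the same point~$z$.
Then $to'$ and~$t'o'$ are equidistant from~$o'$ and lie within $C+O(1)$ of~$[o',z]$.
Their distance is at most $4C+O(1)<D$, so $t=t'$.
By induction, the words agree.
\end{proof}

Thus, $T$ freely generates a semigroup~$T^+$ of loxodromic elements.
By~\eqref{eq:T}, every quotient of~$G$ into which $T^+$ injects has growth rate greater than $\omega(G)-\eta$.

\section{Making small subgroups finite}

The goal of this section is to prove Proposition~\ref{prop:small}, which refines Wise's special quotient theorem~\cite{wi21}.

\begin{lemma} \label{lem:mild}
Let $G\in\CC$ and let $\PP$ be a finite almost malnormal family of infinite quasiconvex subgroups of infinite index.
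Given $F$ and~$\eta$, there are finite index subgroups $P'\leq P$ such that every filling with $N_P\leq P'$ is $(F,\eta)$-mild.
\end{lemma}

\begin{proof}
Since $G$ is residually finite, the~$P'$ can be chosen so that these fillings are as long as we wish.
By Theorem~\ref{theo:fill}, the filling~$\bar G$ is then hyperbolic and cubulated.
The growth estimate follows from Theorem~\ref{theo:fill}.\eqref{f2} and Lemma~\ref{lem:T}, applied to the cusped spaces $Z$ and~$\bar Z$.

Fix $t\in T$.
The points $t^k\bar o$ form a quasi-geodesic of~$\bar Z$ with constants independent of the filling.
An element of a finite normal subgroup of~$\bar G$ commutes with a nontrivial power of~$t$, so it fixes both endpoints of this quasi-geodesic.
Having finite order, it moves~$\bar o$ by a uniformly bounded amount.
By Theorem~\ref{theo:fill}.\eqref{f2}, it is the image of an element of a finite set $F'\subset G$ independent of the filling.

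Let $x\in F\cup F'$ be nontrivial.
Its normal closure is infinite, so it contains an element~$u_x$ which is loxodromic on~$Z$.
Replacing $u_x$ with a power, we may assume that the points $u_x^ko$ satisfy the assumptions of Lemma~\ref{lem:hyp}.\eqref{h3}.
For long fillings, so do the points~$u_x^k\bar o$, and $u_x$ has infinite order in~$\bar G$.
Hence the image of~$x$ lies in no finite normal subgroup.
This proves both that $\bar G\in\CC$ and that the elements of~$F$ survive.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
We may assume that $H$ is quasiconvex of infinite index, and argue by induction on its height~$k$.
There is nothing to prove if $k=0$.
Otherwise, choose $g_1,\dots,g_k$ in distinct cosets of~$H$, and apply Theorem~\ref{theo:height} to the elements $g_i^{-1}g_j$ with $i\neq j$.
The members of~$\PP$ have infinite index, so Lemma~\ref{lem:mild} applies.
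We obtain an arbitrarily mild quotient in which the image of~$H$ is quasiconvex, of height less than~$k$ and of index at least~$k$.
In an infinite group, the height of a finite index subgroup equals its index.
Therefore, the image of~$H$ has infinite index, and the induction proceeds.
\end{proof}

The next statement will control the conjugacy growth.

\begin{proposition} \label{prop:orders}
Let $G\in\CC$.
For $R$ large enough, the following can be achieved by mild quotients: all elements of~$B_{\bar G}(R)$ have finite order, and their orders take at most $R^2$ values.
\end{proposition}

\begin{proof}
Let $G'$ be a torsion-free normal subgroup of finite index~$m$.
Let $\PP$ consist of representatives of the conjugacy classes of the groups~$E(g)$, where $g\in B_G(R)$ has infinite order.
This family is almost malnormal.
For $P\in\PP$, the group $P\cap G'$ is infinite cyclic, generated by some~$z_P$.
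Take $N_P=\langle z_P^k\rangle$ with the same~$k$ for all~$P$.
If $k$ is sufficiently divisible, this filling is $(F,\eta)$-mild, each $P/N_P$ embeds, and no nontrivial element of finite order is killed.

Let $g\in B_G(R)$ have infinite order.
Then $g^m$ is conjugate to some~$z_P^j$.
Comparing stable norms gives $0<|j|\leq CR$, where $C$ does not depend on~$R$.
The image of~$g^m$ has order $k/\gcd(k,j)$, and the order of the image of~$g$ is this number multiplied by a divisor of~$m$.
This leaves at most $mCR$ values.
The elements of finite order in~$G$ contribute a number of values bounded independently of~$R$.
\end{proof}

\section{Almost invariant measures}

In this section, we establish the step responsible for amenability.

\begin{proposition} \label{prop:reiter}
Let $G\in\CC$ and $\epsilon>0$.
The following can be achieved by mild quotients: there is a finitely supported probability measure~$\mu$ on~$\bar G$ with $\|\mu s-\mu\|_1<\epsilon$ for every $s\in S$.
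\end{proposition}

\begin{proof}
Let $G$ act geometrically on an essential cube complex~$Y$ with base vertex~$o$.
Let $U$ be a hyperplane.
Its stabilizer~$J$ has finitely many orbits of edges dual to~$U$, say~$b$.
Since $J$ is separable and of infinite index, it lies in subgroups~$G'$ of arbitrarily large finite index.

The hyperplanes of the orbit~$G'U$ cut the vertex set of~$Y$ into convex \emph{regions}.
Each region contains an endpoint of an edge dual to one of them, so there are at most $2b$ orbits of regions under~$G'$.
Color each coset~$G'g$ by the orbit of the region containing~$go$.
Let $D$ be a region of the most frequent color and $H$ be its stabilizer in~$G'$.
The set
\[
\Omega=\{Hg\mid go\in D\}\subset H\backslash G
\]
maps bijectively onto the set of cosets of that color.
Hence $\card\Omega\geq[G:G']/2b$.

Suppose that $Hg\in\Omega$ and $Hgs\notin\Omega$.
Then one of the $|o\,so|$ hyperplanes~$U'$ separating $o$ from~$so$ satisfies $gU'\in G'U$.
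Since $J\leq G'$, this condition determines~$G'g$ from~$U'$.
Therefore,
\[
\card(\Omega s\setminus\Omega)\leq|o\,so|.
\]
If the index of~$G'$ is large, the uniform probability measure~$\nu$ on~$\Omega$ satisfies $\|\nu s-\nu\|_1<\epsilon$ for every $s\in S$.

The group~$H$ acts cocompactly on the convex set~$D$, so it is quasiconvex.
It has infinite index because $D$ lies in a half-space and $Y$ is essential.
By Proposition~\ref{prop:small}, its image~$\bar H$ is finite in an arbitrarily mild quotient~$\bar G$.
Push $\nu$ forward to~$\bar H\backslash\bar G$, and spread the mass of each coset uniformly over its elements.
Both operations commute with right translations and do not increase $\ell^1$-norms.
The resulting measure is the required~$\mu$.
\end{proof}

\section{A relator transverse to the hyperplanes} \label{sec:rel}

In this section and the next, $K$ is a hyperbolic group acting geometrically on a ${\rm CAT}(0)$ cube complex~$Y$, subdivided as in Theorem~\ref{theo:cube}, with base vertex~$o$.
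We denote by~$A_h$ an axis of an element~$h$ of infinite order.

\begin{definition}
A subgroup $H\leq K$ is \emph{transverse} if it is non-elementary, normalizes no nontrivial finite subgroup of~$K$, and preserves no nonempty finite set of hyperplanes.
\end{definition}

Fix a transverse subgroup~$H$ and an element $s\in K$.

\begin{lemma} \label{lem:c}
There is $c\in H$ of infinite order such that $\diam_{A_c}(\hat U)$ is bounded independently of the hyperplane~$U$.
\end{lemma}

\begin{proof}
For $h$ of infinite order, let $\Pi(h)$ be the set of hyperplanes whose carrier follows all of~$A_h$.
This set is finite and depends only on the endpoints of~$A_h$.
If $\hat U$ follows~$A_h$ for long enough, then many of the carriers~$h^i\hat U$ pass near one point, so two of these hyperplanes coincide.
Thus there is~$D_h$ such that $\diam_{A_h}(\hat U)>D_h$ implies $U\in\Pi(h)$.

Choose $c\in H$ of infinite order with $\card\Pi(c)$ minimal, and suppose that $\Pi(c)$ is nonempty.
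By transversality, some $H$-conjugate~$c'$ of~$c$ has $\Pi(c')\neq\Pi(c)$.
Then $c$ and~$c'$ have no common fixed point in~$\partial K$.
For large~$n$, Lemma~\ref{lem:hyp}.\eqref{h3} shows that $h=c^nc'^n$ has infinite order, and that $A_h$ passes within a distance independent of~$n$ from $c'^{-n}o$, $o$ and~$c^no$.
A carrier which follows all of~$A_h$ then follows both $A_c$ and~$A_{c'}$ along a length tending to infinity with~$n$.
Hence $\Pi(h)\subset\Pi(c)\cap\Pi(c')$, contradicting minimality.
\end{proof}

The group~$H$ contains two non-commensurable elements~$a$ with $E(a)=\langle a\rangle$, \cf~\cite[\S3]{ol93} or~\cite[\S5]{hull}.
Fix one which is not commensurable with~$c$, and set
\[
r=r_n=s\;a^nc^n\;a^{2n}c^n\cdots a^{n^2}c^n.
\]
Observe that $r\in sH$.
From now on, $n$ is large and implicit constants do not depend on~$n$.

\begin{lemma} \label{lem:pieces}
The element~$r$ has infinite order, and its translation length~$\ell$ is comparable to~$n^3$.
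For every hyperplane~$U$ and every $g\notin\langle r\rangle$,
\[
\diam_{A_r}(\hat U)=O(n^2)\quad\mbox{and}\quad\diam_{A_r}(gA_r)=O(n^2).
\]
\end{lemma}

\begin{proof}
By properness and the choice of~$a$, a translate of~$A_a$ follows a translate of~$A_c$, or another translate of~$A_a$, along a length~$O(1)$ only.
Thus Lemma~\ref{lem:hyp}.\eqref{h3} applies to the bi-infinite word $\cdots rrr\cdots$.
It shows that $r$ has infinite order and that $A_r$ is a succession of $a$-\emph{blocks} and $c$-\emph{blocks}, which follow translates of $A_a$ and~$A_c$.
Up to~$O(1)$, the length of a block is the translation length of the corresponding power.
This gives the estimate of~$\ell$.
By Lemma~\ref{lem:c}, a carrier cannot follow a whole $c$-block, whence the first bound.

A translate of~$A_a$ which follows~$A_r$ along more than a fixed constant must be the one attached to an $a$-block.
It then follows~$A_r$ exactly along this block, up to~$O(1)$.
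The length of an $a$-block, known up to~$O(1)$, determines it modulo~$\langle r\rangle$.

Suppose that $\diam_{A_r}(gA_r)$ exceeds a large multiple of~$n^2$.
Then $A_r$ follows the images under~$g$ of two consecutive $a$-blocks and of the neighboring $c$-blocks.
Let $L_1\neq L_2$ be the translates of~$A_a$ attached to these two $a$-blocks.
By the previous paragraph, $gL_i=r^{k_i}L_i$ for some integers~$k_i$.
The two blocks lie within $O(n^2)$ of each other, and so do their images, so $k_1=k_2$.
Hence $r^{-k_1}g$ stabilizes both $L_1$ and~$L_2$.
It is trivial because $\langle a\rangle$ is malnormal.
\end{proof}

\section{Walls in the quotient} \label{sec:walls}

Let $N$ be the normal closure of~$r$ and $\bar K=K/N$.
The purpose of this section is to prove the following.

\begin{proposition} \label{prop:cub}
For $n$ large enough, $\bar K$ is hyperbolic and cubulated.
\end{proposition}

The walls we use are those of Wise's cubical small cancellation theory~\cite{wi04,wi21}, see also~\cite{fw}.
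The cubulation theorems there concern quotients of fundamental groups of cube complexes.
Here $K$ has torsion and $r$ need not lie in a torsion-free subgroup of finite index, so we give a direct proof. \\

In this section, an \emph{axis} is a translate of~$A_r$.
Each axis~$A$ is translated by~$\ell$ under a conjugate~$r_A$ of~$r$.
By Lemma~\ref{lem:pieces} and Theorem~\ref{theo:sc}, the group~$\bar K$ is hyperbolic, and there is $\theta=o(\ell)$, with $\theta\geq1$, such that
\begin{equation} \label{eq:pieces}
\diam_A(A')\leq\theta\quad\mbox{and}\quad\diam_A(\hat U)\leq\theta
\end{equation}
for all axes $A\neq A'$ and all hyperplanes~$U$.
Furthermore, for every vertex~$x$ and every $g\in N\setminus\{e\}$, some axis~$A$ satisfies
\begin{equation} \label{eq:green}
\diam_A(\{x,gx\})\geq\ell-\theta.
\end{equation}
In particular, $N$ acts freely on the $1$-skeleton of~$Y$.
The group~$\bar K$ acts geometrically on the quotient graph~$\bar Y$. We write~$\bar x$ for the image of a vertex~$x$.

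If $|\bar x\bar y|=|xy|$, then every axis~$A$ satisfies
\begin{equation} \label{eq:half}
\diam_A([x,y])\leq\tfrac{\ell}{2}+O(1).
\end{equation}
Otherwise, by Lemma~\ref{lem:hyp}.\eqref{h2}, one of the points~$r_A^{\pm1}y$ would be closer to~$x$ than~$y$.

We say that a segment~$[x,y]$ is \emph{reduced} if $\diam_A([x,y])\leq2\ell/3$ for every axis~$A$.

\begin{lemma} \label{lem:reduced}
If $[x,y]$ is reduced, then $|\bar x\bar y|\geq\frac13|xy|$.
\end{lemma}

\begin{proof}
We argue by induction on~$|xy|$.
Let $y'\in Ny$ be closest to~$x$. We may assume $y'\neq y$.
Let $A$ be given by~\eqref{eq:green} for the pair $y,y'$, and let $p,q,q'$ be projections of $x,y,y'$ to~$A$.
Set $u=|pq'|$.
We have $|qq'|\geq\ell-\theta$, $|pq|\leq2\ell/3$ and $u\leq\ell/2+O(1)$.
Hence $p$ lies between $q$ and~$q'$, and
\[
u\geq\tfrac{\ell}{3}-\theta,\qquad|pq|\geq\ell-u-\theta.
\]
One of the points $r_A^{\pm1}q'$ lies at distance $\ell-u$ from~$p$ in the direction of~$q$.
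By Lemma~\ref{lem:hyp}.\eqref{h2}, it is within~$O(\theta)$ of a vertex $x_1\in[x,y]$ with $|xx_1|=|xp|+\ell-u+O(\theta)$.
In particular, $x_1\neq x$. Moreover,
\[
|\bar x_1\bar y|\leq|q'y'|+O(\theta)=|\bar x\bar y|-|xp|-u+O(\theta)\leq|\bar x\bar y|-\tfrac13|xx_1|.
\]
We conclude by applying the induction hypothesis to~$[x_1,y]$.
\end{proof}

\begin{definition}
A \emph{broken line} is a concatenation $\beta_0\alpha_1\beta_1\cdots\alpha_k\beta_k$ of geodesic segments, with $k\geq1$, such that
\begin{itemize}
\item $\alpha_i$ lies on an axis~$A_i$, its length is between $\ell/10$ and~$\ell/2$, and $A_i\neq A_{i+1}$;
\item each of $\beta_1,\dots,\beta_k$ lies in a carrier;
\item $\diam_{A_1}(\beta_0)=O(\theta)$, and $\diam_A(\beta_0)\leq\ell/2+O(\theta)$ for every axis~$A$.
\end{itemize}
The segments~$\beta_i$ may be reduced to points.
\end{definition}

\begin{lemma} \label{lem:broken}
Consider a broken line from $x$ to~$y$.
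Then $[x,y]$ is reduced, lies within~$O(\theta)$ of the broken line, and is longer than~$\beta_0$ by at least~$\ell/20$.
\end{lemma}

\begin{proof}
Let $z_i$ be the midpoint of~$\alpha_i$, and set $z_0=x$ and $z_{k+1}=y$.
By~\eqref{eq:pieces}, the points $z_{i-1}$ and~$z_{i+1}$ project to~$A_i$ within~$O(\theta)$ of the initial and terminal points of~$\alpha_i$, respectively.
By Lemma~\ref{lem:hyp}.\eqref{h2}, we get $(z_{i-1}|z_{i+1})_{z_i}=O(1)$, and consecutive points~$z_i$ are at distance at least $\ell/20-O(\theta)$.
Thus Lemma~\ref{lem:hyp}.\eqref{h3} applies.
Moreover, $[z_i,z_{i+1}]$ passes within~$O(\theta)$ of both endpoints of~$\beta_i$, by Lemma~\ref{lem:hyp}.\eqref{h1}.
Hence $[x,y]$ splits into consecutive \emph{pieces} at Hausdorff distance~$O(\theta)$ from $\beta_0,\alpha_1,\dots,\beta_k$.
The last two assertions follow.

If $[x,y]$ is not reduced, it has a subsegment~$\sigma$ of length~$3\ell/5$ which follows an axis~$A$.
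This subsegment meets a bounded number of pieces.
Call a piece \emph{exceptional} if it corresponds to some~$\alpha_i$ with $A_i=A$, or to~$\beta_0$ when $A_1\neq A$.
An exceptional piece covers a length at most $\ell/2+O(\theta)$ of~$\sigma$, and any other piece covers a length~$O(\theta)$.
So $\sigma$ meets two exceptional pieces.
Between them lies a whole piece corresponding to some~$\alpha_j$ with $A_j\neq A$.
It covers a length at least $\ell/10-O(\theta)$ of~$\sigma$, a contradiction.
\end{proof}

\begin{definition}
Two hyperplanes are \emph{opposite along} an axis~$A$ if they cross~$A$ at points at distance~$\ell/2$.
A \emph{wall} is a class~$\WW$ of the equivalence relation on hyperplanes generated by opposition and by the action of~$N$.
We denote by~$\bar W$ the image in~$\bar Y$ of the set of edges dual to the hyperplanes of~$\WW$.
\end{definition}

Let $U_0\in\WW$.
Every hyperplane of~$\WW$ is an $N$-translate of the last term of a \emph{chain} $U_0,\dots,U_k$, where $U_{i-1}$ and~$U_i$ are opposite along an axis~$A_i$ and $A_i\neq A_{i+1}$.
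Indeed, if $A_i=A_{i+1}$, then $U_{i+1}\in\langle r_{A_i}\rangle U_{i-1}$, and we can shorten the sequence by translating its tail.

A chain with $k\geq1$ gives a broken line from any vertex of~$\hat U_0$ to any vertex of~$\hat U_k$, with $\beta_i\subset\hat U_i$ and with all~$\alpha_i$ of length~$\ell/2$.
We may reverse the direction in which $\alpha_1$ leaves its initial point, at the cost of translating the rest of the line by $r_{A_1}^{\pm1}\in N$.

\begin{lemma} \label{lem:wall}
The set~$\bar W$ is quasiconvex, and its stabilizer acts cocompactly on it.
The vertices of~$\bar Y$ split into two sides such that $\bar W$ is the set of edges joining the two sides.
\end{lemma}

\begin{proof}
Two vertices of~$\bar W$ have lifts $x,y$ which lie in one carrier~$\hat U$ with $U\in\WW$, or are joined by the broken line of a chain.
In both cases $[x,y]$ is reduced and its image stays within~$\ell$ of~$\bar W$.
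By Lemma~\ref{lem:reduced}, this image is a $3$-bi-Lipschitz path.
As $\bar Y$ is hyperbolic, $\bar W$ is quasiconvex.
The sets~$\bar W$ form a $\bar K$-invariant partition of the edges of~$\bar Y$, whence cocompactness.

Let $\varepsilon(x,y)\in\Z/2\Z$ be the parity of the number of hyperplanes of~$\WW$ separating $x$ from~$y$.
This function is $N$-invariant and satisfies $\varepsilon(x,z)=\varepsilon(x,y)+\varepsilon(y,z)$.
So $g\mapsto\varepsilon(x,gx)$ is a homomorphism on~$N$ which does not depend on~$x$.
Taking $x\in A$, we see that it vanishes on~$r_A$, because the hyperplanes crossing a period of~$A$ come in opposite pairs.
Therefore, $\varepsilon(o,\cdot)$ descends to~$\bar Y$ and defines the two sides.
\end{proof}

\begin{lemma} \label{lem:sep}
For every geodesic line~$\bar\gamma$ of~$\bar Y$, there is a wall such that $\bar W$ contains exactly one edge of~$\bar\gamma$, and the distance to~$\bar W$ tends to infinity at both ends of~$\bar\gamma$.
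\end{lemma}

\begin{proof}
Let $\gamma$ be a lift of~$\bar\gamma$. Its subsegments satisfy~\eqref{eq:half}.
If $\diam_A(\gamma)>\ell/3$ for some axis~$A$, let $m$ be a vertex in the middle of the part of~$\gamma$ which follows~$A$.
Otherwise, let $m$ be any vertex of~$\gamma$. \\

\noindent{\bf Fact 1.} \emph{If an axis~$A'$ passes within~$O(\theta)$ of~$m$, then $\diam_{A'}([m,z])\leq\ell/3$ for every $z\in\gamma$.} \\

Only the first case requires an argument.
If $A'=A$, the diameter is at most $\ell/4+O(1)$.
If $A'\neq A$ and the bound fails, then $[m,z]$ follows both $A$ and~$A'$ along a common length $\ell/6-O(\theta)$, which contradicts~\eqref{eq:pieces}. \\

\noindent{\bf Fact 2.} \emph{Some hyperplane~$U_0$ crosses~$\gamma$ and has a carrier whose projection to~$\gamma$ lies within~$O(1)$ of~$m$.} \\

Consider the hyperplanes dual to the $D$ edges of~$\gamma$ after~$m$, and the two points~$m^\pm$ of~$\gamma$ at distance~$2D$ from~$m$.
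If one of these carriers has a point projecting beyond~$m^\pm$, then by convexity and Lemma~\ref{lem:hyp}.\eqref{h1}, it passes within~$O(1)$ of~$m^\pm$.
The number of carriers doing so is bounded independently of~$D$.
It suffices to take $D$ larger than this bound. \\

Let $\WW$ be the wall of~$U_0$.
Consider a vertex $z\in\gamma$, a chain $U_0,\dots,U_k$ and a vertex $y\in\hat U_k$.
By Fact~2, for every $v\in\hat U_0$ the segment~$[z,v]$ passes within~$O(1)$ of~$m$.
With \eqref{eq:pieces} and~\eqref{eq:half}, this gives
\begin{equation} \label{eq:zv}
|zv|\geq|zm|-O(1)\quad\mbox{and}\quad\diam_A([z,v])\leq\tfrac{\ell}{2}+O(\theta)\quad\mbox{for every axis }A.
\end{equation}

Suppose $k=0$.
Then $[z,y]$ is reduced, so $3|\bar z\bar y|\geq|zy|\geq|zm|-O(1)$.
In particular, $\bar z=\bar y$ implies $z=y$.
As $N$ acts freely, $\gamma$ crosses no $N$-translate of~$U_0$ other than~$U_0$.

Suppose $k\geq1$.
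Let $v\in\hat U_0$ be the initial point of~$\alpha_1$ and $p$ be a projection of~$z$ to~$A_1$.
We claim that $|pv|\leq\ell/3+O(\theta)$.
Indeed, $m$ projects to~$A_1$ within~$O(\theta)$ of~$v$, by~\eqref{eq:pieces}.
If $|pv|>\ell/3$, it follows that $[m,z]$ passes within~$O(\theta)$ of~$v$.
Fact~2 then gives $|mv|=O(\theta)$, and the claim follows from Fact~1.

Direct $\alpha_1$ so that it contains~$p$.
Remove its part~$[v,p]$, which leaves a length at least $\ell/6-O(\theta)$, and take $\beta_0=[z,p]$.
This segment has bounded projection to~$A_1$ and lies within~$O(1)$ of~$[z,v]$.
By~\eqref{eq:zv}, we obtain a broken line from~$z$ to a point of~$Ny$.
Lemmas \ref{lem:reduced} and~\ref{lem:broken} yield
\[
3\,|\bar z\bar y|\geq|zp|+\tfrac{\ell}{20}\geq\max\{\tfrac{\ell}{20},\,|zm|-\ell\}.
\]
Thus $U_0$ is the only hyperplane of~$\WW$ crossed by~$\gamma$, and the distance from~$\bar z$ to~$\bar W$ tends to infinity with~$|zm|$.
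\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cub}]
Join two distinct points of~$\partial\bar K$ by a geodesic line, and take the wall given by Lemma~\ref{lem:sep}.
Let $J$ be the subgroup preserving each side of~$\bar W$.
By Lemma~\ref{lem:wall}, it is quasiconvex and acts cocompactly on~$\bar W$.
It has codimension one, since both sides contain points arbitrarily far from~$\bar W$.
The vertices close enough to a point of $\partial\bar K\setminus\partial J$ are joined by geodesics avoiding~$\bar W$, so they lie on one side.
This splits $\partial\bar K\setminus\partial J$ into two $J$-invariant open sets, each containing one of the two given points.
We conclude with Theorem~\ref{theo:bw}.
\end{proof}

\section{Absorbing elements into subgroups} \label{sec:abs}

We now check that the previous quotients are mild.
It will be useful to let the element~$s$ lie outside~$G$.

\begin{proposition} \label{prop:abs}
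Let $K$, $H$ and~$s$ be as in Section~\ref{sec:rel}.
Suppose that $H\leq G\leq K$, where $G\in\CC$ and $K=\langle G,s\rangle$.
Let $F\subset K\setminus\{e\}$ be finite and $\eta>0$.
Then there is an epimorphism $\pi:K\to\bar G$ which kills no element of~$F$, such that $\pi(s)\in\pi(H)$ and $\bar G=\pi(G)$ is an $(F\cap G,\eta)$-mild quotient of~$G$.
\end{proposition}

\begin{proof}
For $n$ large, let $\bar G$ be the quotient of~$\bar K$ by its maximal finite normal subgroup.
It is hyperbolic and cubulated by Proposition~\ref{prop:cub}.
Since $r\in sH$, we have $\pi(s)\in\pi(H)$, and $G$ surjects onto $\bar K$ and~$\bar G$.

As $H$ is transverse, $K$ has no nontrivial finite normal subgroup.
So the normal closure of each $x\in F$ contains an element~$u_x$ of infinite order.
This element is not commensurable with both $a$ and~$c$.
Hence $A_{u_x}$ follows the translates of~$A_r$ along a length~$O(n^2)$ only.
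By~\eqref{eq:green}, no nontrivial power of~$u_x$ lies in~$N$.
Therefore, $\pi(x)\neq e$.

Apply Lemma~\ref{lem:T} to the action of~$G$ on the cusped space~$Z$ of $(K,\langle a\rangle)$.
The resulting set~$T$ does not depend on~$n$, and no element of~$T^+$ is conjugate into~$\langle a\rangle$.
Since the orbit map $K\to Z$ is Lipschitz, the prefixes of words in~$T$ give uniform quasi-geodesics in~$Y$ as well.

Suppose that distinct elements $w,w'\in T^+$ agree modulo~$N$.
By~\eqref{eq:green}, the segment $[wo,w'o]$ of~$Y$ follows a whole $a$-block.
As triangles are thin, one of $[o,wo]$ and~$[o,w'o]$, say the first, follows a translate~$gA_a$ along a length tending to infinity with~$n$.
Then arbitrarily many prefixes of~$w$ lie in $g\langle a\rangle B$, where $B\subset K$ is a finite set independent of~$n$.
Two of them lie in the same set $g\langle a\rangle b$.
The subword between them belongs to $T^+\cap b^{-1}\langle a\rangle b$, which is empty.
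Thus $T^+$ injects into~$\bar K$, and $\omega(\bar G)=\omega(\bar K)>\omega(G)-\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
Let $K=G$ act on an essential cube complex.
Cyclic subgroups and hyperplane stabilizers are quasiconvex of infinite index.
The same holds for the normalizer of a nontrivial finite subgroup, since a finite subgroup with finitely many conjugates has finite normal closure.
Hence a subgroup which is not small is transverse, and Proposition~\ref{prop:abs} applies.
\end{proof}

\begin{proposition} \label{prop:finite}
Let $G\in\CC$. Each of the following can be achieved by mild quotients.
\begin{enumerate}
\item A given isomorphism between finite subgroups of~$G$ is induced by a conjugation.
\item A given finite group embeds in the quotient.
\end{enumerate}
\end{proposition}

\begin{proof}
In the first case, let $K$ be the corresponding HNN extension of~$G$, with stable letter~$s$.
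In the second case, we add the generators of the finite group one at a time.
So we may assume that it has the form $\Phi=\langle\Phi_0,s\rangle$ with $\Phi_0\leq G$, and we set $K=G*_{\Phi_0}\Phi$.

Let $G$ act on an essential cube complex~$Y_0$ in which finite subgroups fix vertices.
In the Bass--Serre tree of~$K$, replace each vertex of type~$G$ with a copy of~$Y_0$, and attach the edges equivariantly at vertices fixed by their stabilizers.
We obtain a hyperbolic ${\rm CAT}(0)$ cube complex~$Y$ on which $K$ acts geometrically.

Every hyperplane of~$Y$ has an infinite $G$-orbit: inside~$Y_0$ because $Y_0$ is essential, and outside~$Y_0$ because the edge groups are finite.
A finite subgroup of~$K$ normalized by~$G$ is centralized by a finite index subgroup of~$G$, and the latter fixes only one vertex of the tree.
So this finite subgroup lies in~$G$ and is trivial.
Thus $G$ is transverse.
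Apply Proposition~\ref{prop:abs} with $H=G$, adding $\Phi\setminus\{e\}$ to~$F$ in the second case.
\end{proof}

\section{Conclusion}

Let $G$ and $\eta<\omega(G)$ be as in Theorem~\ref{theo:main}.
The quotient~$G_0$ of~$G$ by its maximal finite normal subgroup lies in~$\CC$, and $\omega(G_0)=\omega(G)$.
Consider the following countable family of requirements on a quotient of~$G$. They are indexed by integers $m\geq1$, generators $s\in S$, finite groups, and elements or finite tuples of elements of~$G$.
\begin{itemize}
\item[(a)] There is a measure as in Proposition~\ref{prop:reiter} with $\epsilon=1/m$.
\item[(b)] The subgroup generated by a given tuple is finite or contains~$s$.
\item[(c)] A given element is trivial, or its normal closure contains~$s$.
\item[(d)] A given finite group embeds.
\item[(e)] If two given tuples generate finite subgroups and correspond under an isomorphism, then they are conjugate.
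\item[(f)] The conclusion of Proposition~\ref{prop:orders} holds for some $R\geq m$.
\end{itemize}

Starting from any group of~$\CC$, each of them can be achieved by mild quotients.
For (a) and~(f), this is Propositions \ref{prop:reiter} and~\ref{prop:orders}, and for (d) and~(e), Proposition~\ref{prop:finite}.
For~(b), use Proposition \ref{prop:small} or~\ref{prop:large}.
For~(c), note that the limit set of an infinite normal subgroup is the whole boundary, unlike that of a quasiconvex subgroup of infinite index.
So a nontrivial normal subgroup is not small, and Proposition~\ref{prop:large} applies.

List the requirements so that each occurs infinitely often.
Define
\[
G_0\to G_1\to G_2\to\cdots
\]
by taking for~$G_{i+1}$ an $(F_i,2^{-i-2}\eta)$-mild quotient of~$G_i$ which satisfies the $i$-th requirement.
Here $F_i$ contains a representative of each conjugacy class of nontrivial elements of finite order, so finite orders are preserved along the sequence.
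Let $\bar G$ be the direct limit.

Let $\Delta$ be such that every point of~$X$ lies within~$\Delta$ of the orbit of~$O$.
Subdividing geodesics of~$X$ gives $B_G(kR)\subset B_G(R+2\Delta)^k$ for every integer $k\geq1$, and this inclusion passes to quotients.
Hence
\[
\log\card B_{G_i}(R+2\Delta)\geq R\,\omega(G_i)\geq R\,(\omega(G)-\tfrac{\eta}{2}).
\]
For fixed~$R$, these finite balls eventually map bijectively onto $B_{\bar G}(R+2\Delta)$.
Therefore, $\omega(\bar G)\geq\omega(G)-\eta/2$, and $\bar G$ is infinite.

The measures of~(a) push forward to almost invariant probability measures on~$\bar G$.
By Reiter's criterion, $\bar G$ is amenable.
This proves~\eqref{m1}.

By~(b), a finitely generated subgroup of~$\bar G$ is either finite or contains the image of~$S$.
By~(c), the group~$\bar G$ is simple.
This proves~\eqref{m2}.

Since finite groups are finitely presented, an isomorphism between finite subgroups of~$\bar G$ lifts to~$G_i$ for all large~$i$.
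Thus (d) and~(e) imply~\eqref{m3}.

In particular, elements of~$\bar G$ with the same order are conjugate.
As finite orders are preserved along the sequence, (f) implies~\eqref{m4}.
The proof of Theorem~\ref{theo:main} is complete. \qed

\end{document}
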